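# Quantum cohomology as a deformation of symplectic cohomology, without monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a Donaldson hypersurface in an arbitrary closed integral symplectic manifold $M^{2n}$. We show that $SH^*(M\setminus D)$ has a formal deformation whose generic cohomology is an explicit direct factor of $QH^*(M)$. The factor is determined by the valuations of the eigenvalues of quantum multiplication by $D$. If $D$ has degree at least $n+1$, the factor is all of $QH^*(M)$ and the skeleton is superheavy. This bound is sharp. The results extend to reduced simple crossings divisors. They also hold for arbitrary weights when $M$ is monotone, and the factor is then the one conjectured by Borman, Sheridan and Varolgunes. We also prove that SH-full sets are superheavy.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and connected. Let $D=D_1\cup\dots\cup D_N$ be an orthogonal simple crossings symplectic divisor, with each $D_i$ connected, such that
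$$[\omega]=\sum_i\kappa_i\,\mathrm{PD}(D_i),\qquad \kappa_i\in\mathbb Z_{>0}.$$
Rational weights become integers after rescaling $\omega$. We also write $D_i$ for $\mathrm{PD}(D_i)$.

Give $X=M\setminus D$ an adapted Liouville form as in [Mc1, BSV]. Let $\mathbb L$ be its skeleton, and let $\rho^0:M\to[0,1]$ be the Liouville coordinate, which is $0$ on $\mathbb L$ and $1$ on $D$. Put $X_\sigma=\{\rho^0\le\sigma\}$, so that $X_0=\mathbb L$.

A programme going back to Seidel [Se2] seeks to recover the Floer theory of $M$ by deforming that of $X$. Its closed-string part asks whether $QH^*(M)$ is a deformation of $SH^*(X)$ and, if not, which part of it is.

### Previous results

* Suppose $2c_1=d[\omega]$ with $d>0$, and all $\lambda_i:=d\kappa_i$ are at most $2$. Borman–Sheridan–Varolgunes [BSV] proved that $QH^*(M)$ is a deformation of $SH^*(X)$. Borman–El Alami–Sheridan [BES] realized the deformation by a Maurer–Cartan element. Pomerleano–Seidel [PS] obtained finer results for smooth anticanonical $D$.
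* If some $\lambda_i>2$, the conclusion can fail, and [BSV, §1.6.2] conjectures which factor of $QH^*(M)$ survives; see also [BES, §1.4]. For smooth $D$ in monotone $M$, Jo–Kang [JK] computed the relative symplectic cohomology of the circle bundles around $D$ in terms of $QH^*(D)$. They deduced that $\mathbb L$ is SH-full modulo the degree of $D$.
* For $c_1=0$ there are comparison and rigidity results in [Mc2, TV, Su1, MSV]. Sun [Su2] proved superheaviness of skeleta in negatively monotone manifolds.
* For general $M$, Groman [Gr1, Gr2] relates the intrinsic symplectic cohomology of a domain to its relative symplectic cohomology. This does not compute the latter.

The comparisons with $QH^*(M)$ in this list all assume that $c_1$ and $[\omega]$ are proportional, because they control actions by indices.

### Results

We assume one of the following.

* **(R)** All $\kappa_i=1$, and $M$ is arbitrary.
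* **(M)** $2c_1=d[\omega]$ with $d>0$, and the weights are arbitrary.

After rescaling $\omega$, case (R) includes every Donaldson hypersurface [Do] in every closed integral symplectic manifold.

The ground field $\Bbbk$ has characteristic zero, or is arbitrary if $M$ is semipositive. Put $QH=QH^*(M;\Bbbk((q)))$, where a sphere class $A$ has weight $q^{\omega(A)}$.

Let $e$ be a primitive idempotent of $QH^{\rm even}$. The residue field of $eQH^{\rm even}$ is a finite extension of $\Bbbk((q))$. Hence all eigenvalues of $D_j\star$ on $eQH$ have the same valuation $v_e(D_j)$. It lies in $(0,\infty]$, because $D_j^{\star(n+1)}\equiv0 \bmod q$. Define
$$\sigma(e)=\max\Big\{0,\ \max_j\Big(1-\frac{v_e(D_j)}{\kappa_j}\Big)\Big\}\in[0,1),\qquad e_\sigma=\sum_{\sigma(e)\le\sigma}e .$$
Write $SH_M$ for relative symplectic cohomology over $\Bbbk((q))$.

**Theorem A.** *Assume (R) or (M).*

1. *For every $\sigma\in[0,1)$, restriction $QH\to SH_M(X_\sigma)$ is surjective with kernel $(1-e_\sigma)QH$. In particular $SH_M(\mathbb L)\cong e_0QH$ as algebras.*
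2. *For every primitive idempotent $e$, the level set $\{\rho^0=\sigma(e)\}$ is $e$-superheavy. If $e_\sigma\neq0$, then $X_\sigma$ is $e_\sigma$-superheavy.*

**Theorem B.** *Assume (R) or (M). There is a differential $\partial=q\partial_1+q^2\partial_2+\cdots$ on $SH^*(X;\Bbbk)[[q]]$ whose cohomology $\mathcal H$ satisfies*
$$\mathcal H[q^{-1}]\cong SH_M(\mathbb L)\cong e_0QH .$$
*The torsion of $\mathcal H$ is killed by a fixed power of $q$. Hence the $q$-adic spectral sequence starting from $SH^*(X)((q))$ degenerates at a finite page and converges to $e_0QH$.*

**Corollary C.** *Let $(M^{2n},\omega_0)$ be any closed integral symplectic manifold. Let $D$ be a smooth or orthogonal simple crossings divisor Poincaré dual to $k[\omega_0]$. If $k\ge n+1$, then $e_0=1$. So $QH^*(M)$ is a deformation of $SH^*(M\setminus D)$, and $\mathbb L$ is superheavy. In particular, $\mathbb L$ meets every heavy set and cannot be displaced by any symplectomorphism.*

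*The same holds over $\mathbb F_p$ for any $k\geq 2$ and any prime $p\mid k$, if $D$ is smooth and connected and $M$ is semipositive (for example, if $\dim M\le6$).*

*Proof.* Take $\omega=k\omega_0$. All quantum corrections are divisible by $q^k$, so $D_j^{\star(n+1)}\equiv0\bmod q^k$. Thus $v_e(D_j)\ge k/(n+1)$. In the second case the class $D$ vanishes mod $p$. The consequences of superheaviness are in [EP]. ∎

The bound is sharp. For smooth $D\subset\mathbb{CP}^n$ in characteristic zero, $v_e(D)=k/(n+1)$, so $e_0=0$ when $k\le n$.

**Corollary D.** *In case (M),*
$$SH_M(\mathbb L)\cong\bigcap_{j:\ \lambda_j>2}\big(\text{generalized $0$-eigenspace of }D_j\star\big).$$

*Proof.* The product is graded with $\deg q=d$, so $v_e(D_j)\in\{2/d,\infty\}$. Moreover $2/d\ge\kappa_j$ if and only if $\lambda_j\le2$. ∎

This is the factor conjectured in [BSV], with the deformed complex taken to be the relative symplectic cochains of $\mathbb L$. We do not compare that complex with the Maurer–Cartan model of [BES].

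Finally, we answer a question left open in [MSV] and recalled in [JK]. A compact set is *SH-full* if every compact set disjoint from it has vanishing relative symplectic cohomology over the Novikov field.

**Theorem E.** *A compact subset of a closed symplectic manifold is SH-full if and only if it is superheavy.*

### Method

Rotation about $D_j$ is a circle action, with moment map $r_j$, defined on only part of $M$. We show that on a suitable piece of $\{r_j=a\}$, the global class $q^{-a}D_j$ is invertible over the Novikov *ring*, up to a fixed amount of torsion. Such a piece can therefore support only eigenvalues of valuation $a$. Invertibility can be checked in arbitrarily short action windows, where no sphere bubbles off. This replaces the action–index estimates.

The invertible class is a local version of Seidel's element [Se1]. For related constructions see [Ri, Ve, Ue].

## 2. Floer-theoretic input

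We use the cohomological conventions of [BSV, MSV], and only orbits that are contractible in $M$. For nondegenerate $H$, the complex $CF(H)$ is the $\Bbbk((q))$-vector space spanned by capped orbits, with $(\gamma,u\#A)=q^{\omega(A)}(\gamma,u)$. The differential, and the continuation maps for $H\le H'$, do not decrease the action $\mathcal A=\int_\gamma H+\int u^*\omega$.

For a *window* $I=(\alpha,\beta]$ with $\beta\le\infty$, let $HF^I(H)$ be the cohomology of $CF^{>\alpha}/CF^{>\beta}$. For a degenerate Hamiltonian $F$ or a compact set $Y$, put
$$HF^I(F)=\varinjlim_{H<F}HF^I(H),\qquad SH^I(Y)=\varinjlim_{H|_Y<0}HF^I(H).$$
Let $C(Y)$ be the $q$-adic completion of the telescope of the complexes $CF^{>-1/2}(H_i)$, for a cofinal sequence $H_i$. Then $SH_M(Y)=H(C(Y))[q^{-1}]$.

Let $\Lambda_0\supset\Lambda_{>0}$ be the universal Novikov ring and its maximal ideal, with variable $T=q$. For $0<\lambda<\infty$ put
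$$A_\lambda(Y)=\bigoplus_{\alpha\in\mathbb R/\mathbb Z}SH^{(\alpha,\alpha+\lambda]}(Y).$$
Here $T^c$ acts by the natural maps $SH^{I+c}\to SH^I$. This is Varolgunes' invariant [Va] with coefficients in $\Lambda_0/T^\lambda$. We have $A_\lambda(M)=H^*(M;\Lambda_{>0})/T^\lambda$. By definition, $A_\lambda(Y)$ is the direct limit of the $A_\lambda(Y')$ over compact neighbourhoods $Y'$ of $Y$.

We use the following standard facts. See [Va, TV, AGV, FOOO], and [AGV, §1.3] for the choice of $\Bbbk$. Virtual techniques enter only through these facts and the standard properties of spectral invariants.

**(F1) Windows.** Adjacent windows give long exact sequences. We have $HF^{I+c}(F+c)=HF^I(F)$, and continuation from $F$ to $F+c$ is the change of window. Continuation along a monotone family is an isomorphism if the endpoints of the window never meet the action spectrum. The PSS map identifies $HF^{(-1/2,\infty)}(0)$ with $H^*(M;\Bbbk[[q]])$.

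**(F2) Products.** For Poisson commuting autonomous $F,F'$ and $\lambda\le\infty$, there are products
$$HF^{(\alpha,\alpha+\lambda]}(F)\otimes HF^{(\alpha',\alpha'+\lambda]}(F')\to HF^{(\alpha+\alpha',\alpha+\alpha'+\lambda]}(F+F'),$$
and likewise on $SH^I(Y)$. They are associative, graded commutative and unital. They are compatible with continuation and change of window, and give the quantum product when $F=F'=0$. Multiplication by a class from an infinite window commutes with the long exact sequences.

**(F3) Short windows.** Nonconstant holomorphic spheres have area at least $1$. So in windows of length at most $1$, all maps are given by classical counts for regular data. In particular, for $C^2$-small autonomous $F$ and regular values $-\frac12\le\alpha<\beta\le\frac12$,
$$HF^{(\alpha,\beta]}(F)=H^*(\{F\le\beta\},\{F\le\alpha\}),$$
compatibly with continuation, products and PSS.

**(F4) Mayer–Vietoris.** If $Y_1,Y_2$ are zero sets of Poisson commuting functions, there is an exact sequence of modules over the quantum ring $H^*(M;\Lambda_0)$:
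$$\cdots\to A_\lambda(Y_1\cap Y_2)\xrightarrow{\ \delta\ }A_\lambda(Y_1\cup Y_2)\to A_\lambda(Y_1)\oplus A_\lambda(Y_2)\to A_\lambda(Y_1\cap Y_2)\to\cdots$$
Indeed, [Va] proves that the corresponding square of torsion-free $\Lambda_0$-complexes is acyclic, so it stays acyclic modulo $T^\lambda$. Restriction maps respect products at chain level by [AGV].

We say that $F$ has *finite spectrum* if its action spectrum is finite modulo $\mathbb Z$. For such $F$ and small $\epsilon>0$, put
$$HF^{\ge0}(F)=HF^{(-\epsilon,\infty)}(F),\qquad \mathrm{gr}(F)=HF^{(-\epsilon,\epsilon]}(F).$$
The image of a class under $HF^{\geq 0}(F)\to\mathrm{gr}(F)$ is its *leading term*.

## 3. Geometry near the divisor

### 3.1. Radial coordinates

We recall the structure built in [BSV, §§2, 4] and summarized in [BES, §§2.3–2.5]. Its construction does not use monotonicity.

There are open sets $U_i\supset D_i$ covering $M\setminus\mathbb L$, and functions $r_i:U_i\to[0,\kappa_i)$ with $r_i^{-1}(0)=D_i$. They generate circle actions that rotate the normal bundles of the $D_i$ with weight one. These actions preserve the overlaps and commute on them.

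Put $p_i=1-r_i/\kappa_i$ on $U_i$, and $p_i=0$ elsewhere. The Liouville field $V$ satisfies $Vp_i=p_i$, and $\rho^0=\max_ip_i$. For some $\delta_0>0$, the sets $\{p_i\ge(1-\delta_0)\rho^0\}$ are closed in $M\setminus\mathbb L$. This is clear near $D$, and follows elsewhere by homogeneity. Put
$$Z_j=\{p_j=\rho^0>0\},\qquad Z_j(c)=\{p_j=\rho^0=c\}.$$
Thus $Z_j(1)=D_j$.

Call a function *basic* if near each point $x$ it is a smooth function of those $p_i$ with $x\in U_i$. Basic functions Poisson commute. Call their zero sets *basic sets*. These are closed under finite unions and intersections, and (F4) applies to any two of them.

For $0<c\le c'$, the sets $X_c$, $Z_j(c)$ and $\{c\le\rho^0\le c'\}$ are basic. To see this, put $f_i=p_i\,\chi_0(p_i)\prod_l\chi_1(p_l/p_i)$. Here $\chi_0,\chi_1$ take values in $[0,1]$; $\chi_0$ vanishes near $0$ and is $1$ on $[c/2,1]$; and $\chi_1$ is $1$ on $[0,1]$ and vanishes beyond $1+\delta_0/2$. The $f_i$ are basic, and the sets in question are preimages of closed sets under $(f_1,\dots,f_N)$.

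### 3.2. A smoothing adapted to one component

Fix $j$ and $0<\delta\ll\delta_0$. Round the corners of the region $\{p_j\le1,\ p_i\le1+\delta\text{ for }i\ne j\}\subset\mathbb R^N$, using a convex regularized maximum with parameter $\delta/4$. Let $\phi$ be the Minkowski gauge of the result, and put $\rho=\phi(p_1,\dots,p_N)$.

The rounded region contains $[0,1]^N$. Its boundary meets this cube exactly in the face $p_j=1$, and is flat near that face. Therefore $\rho$ is smooth off $\mathbb L$, $V\rho=\rho$, and
$$p_j\le\rho\le\rho^0\le(1+\delta)\rho,\qquad \rho^{-1}(1)=D_j,\qquad \rho=p_j\text{ near }Z_j. \tag{1}$$
By convexity and homogeneity, $d\phi(v)\le\phi(v)$ for every $v$. Hence
$$\partial_i\phi\ge0,\qquad\sum_i\partial_i\phi\le1,\qquad\partial_i\phi<1\ \text{ for }i\ne j. \tag{2}$$
Also $\partial_i\phi=0$ unless $p_i\ge(1-\delta)\rho$.

Let $H=h(\rho)$, with $h$ convex, nondecreasing and constant near $0$. Then $dH=-\sum\nu_i\,dr_i$, where $\nu_i=h'(\rho)\,\partial_i\phi/\kappa_i$. A point is $1$-periodic exactly when, for each $i$, either it lies on $D_i$ or $\nu_i\in\mathbb Z$. Its orbit has an *outer cap*, obtained by sweeping it towards $D$. With this cap,
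$$\mathcal A=H+\sum_i\nu_ir_i,\qquad\text{mean index}=2\sum_i\nu_i \tag{3}$$
(see [BES, §2.5]; the linearized flow is a rotation composed with a commuting shear).

Such an $H$ has finite spectrum. Indeed, suppose the orbit lies on $D_i$ exactly for $i\in I$. Its action is then a critical value, hence the minimum, of the convex function $h(\phi(p))+\sum_{i\notin I}\nu_i\kappa_i(1-p_i)$ on $\{p_i=1 \text{ for } i\in I\}$. Only finitely many $I$ and $(\nu_i)_{i\notin I}$ occur.

### 3.3. Local Floer cohomology

A *domain* is a compact set $W=\{\chi\le0\}\subset U_j$, where $\chi$ is basic and $0$ is a regular value. A *cutoff* for $W$ is a function $G=\epsilon g(\chi)$, where $g$ vanishes on $(-\infty,0]$, has positive derivative on a short interval starting at $0$, and equals $1$ afterwards.

Let $K$ be basic with finite spectrum, and suppose $K=-mr_j$ near $W$ for some $m\in\mathbb Z$. If the interval is short and $\epsilon$ is small, then $K+G$ has finite spectrum. Its orbits of integer action are exactly those in $W$, and they form an isolated set of orbits. We always take cutoffs this small.

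**Lemma 1.** *There are isomorphisms $\mathrm{gr}(K+G)\cong H^*(W)$ with the following properties.*

* *For fixed $W$, products correspond to cup products.*
* *For fixed $m$, and $K\le K'$, $G\le G'$, continuation corresponds to restriction from $W$ to $W'$.*
* *$H^i(W)$ has degree $i+2m$ with respect to outer caps.*

*Proof.* For $K=0$ this is (F3). In general, the groups and maps count solutions whose energy tends to zero with the size of the nondegenerate perturbation. By Gromov compactness, these solutions stay close to the isolated sets of orbits just described, where $K=-mr_j$.

On the cylinder or pair of pants $\Sigma$, the multiples of $r_j$ contribute a Hamiltonian term $-r_j\otimes\beta$, where $\beta$ is closed with integer periods. So $\beta$ is the differential of a map $\Sigma\to\mathbb R/\mathbb Z$. Acting on solutions by this map removes the term, and conjugates the almost complex structure and the perturbation. This identifies the moduli spaces and their linearized operators with those for $K=0$. As in the Seidel representation, orientation lines change by the determinant line of a complex linear operator, and degrees change by $2m$. ∎

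This is the loop invariance of local Floer cohomology and its product; compare [GG].

For $m=1$, we call a class in $\mathrm{gr}(K)$ a *unit along* a set $Y$ if its image in $\mathrm{gr}(K+G)\cong H^*(W)$ is invertible for some domain $W\supset Y$. Equivalently, the $H^0$ component of this image is nowhere zero.

## 4. The divisor class is a local unit

**Proposition 2.** *Assume (R) or (M). Fix $j$ and $c\in(0,1]$, and put $a=\kappa_j(1-c)$. There are a basic function $K\ge-\kappa_j$ with finite spectrum and an even class $\xi\in HF^{\ge0}(K)$ such that:*

*(a) $K\le-a$ on $X_c$, and $K=-r_j$ near $Z_j(c)$;*

*(b) $\xi$ and $D_j\in HF^{\ge0}(0)$ have the same image in $HF^{\ge0}(K+\kappa_j)$;*

*(c) the leading term of $\xi$ is a unit along $Z_j(c)$.*

### 4.1. Slow Hamiltonians

**Lemma 3.** *Let $K$ be basic with finite spectrum. Suppose that $-1<K\le0$, that $K^{-1}(0)=D_j$, and that $K=-r_j$ near $D_j$. Suppose that $tK$ has no nonconstant $1$-periodic orbits for $0<t<1$, and that those of $K$ have integer action.*

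*Then $\mathrm{gr}(K)\cong H^*(M,M\setminus D_j)$. There is a class $\xi\in HF^{\ge0}(K)$ that maps to $D_j\in HF^{\ge0}(0)$ and whose leading term is the Thom class. The Thom class is a unit along every connected domain $W$ that contains $D_j$ in its interior and near which $K=-r_j$.*

*Proof.* Choose $t_0\in(0,\frac12)$ so that $t_0K$ is $C^2$-small. The nonzero critical values of $K$ lie in a compact subset of $(-1,0)$. So for small $\epsilon$ and all $t\in[t_0,1]$, the spectrum of $tK$ meets $[-\epsilon,\epsilon]$ only in $0$. By (F1) and (F3),
$$HF^{\ge0}(K)\cong HF^{(-\epsilon,\infty)}(t_0K),\qquad \mathrm{gr}(K)\cong HF^{(-\epsilon,1/2]}(t_0K)=H^*(M,M\setminus D_j).$$
For the Hamiltonian $t_0K$ there is an exact sequence
$$HF^{(-\epsilon,\infty)}\to HF^{(-1/2,\infty)}\oplus HF^{(-\epsilon,1/2]}\to HF^{(-1/2,1/2]}.$$
Its last three groups are $H^*(M;\Bbbk[[q]])$, $H^*(M,M\setminus D_j)$ and $H^*(M)$. The class $D_j$ and the Thom class agree in $H^*(M)$. This gives $\xi$.

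For a small cutoff $G$ of $W$ we have $K\le K+G\le t_0K$. Consider the continuation map
$$H^*(W)\cong\mathrm{gr}(K+G)\to H^*(M,M\setminus D_j).$$
It counts cylinders of almost zero energy, all of whose loops are close to orbits of the circle action. Such cylinders carry outer caps to outer caps. So the map sends $H^i(W)$ into $H^{i+2}$. A class mapping to the Thom class therefore has nonzero $H^0$ component, and it is invertible because $W$ is connected. ∎

**Proof of Proposition 2 for $c=1$.** Take $K=h(p_j)-h(1)$. Here $h$ is convex, vanishes on $[0,1-\eta]$ for a small $\eta$, and has slope $\kappa_j$ near $1$. Lemma 3 applies. ∎

**Proof of Proposition 2 in case (R).** Take $K=h(\rho)-1$. Here $h$ is convex, is a positive constant near $0$, and satisfies $h(x)=x$ for $x\ge c/2$. Property (a) follows from (1).

A nonconstant orbit of $tK$ has $th'\partial_i\phi\ge1$ for some $i$. By (2), this forces $t=1$, $h'=1$ and $d\phi=dp_j$. Then $h(\rho)=\rho=p_j$, so the action (3) is zero.

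The set $Z_j\cap\{\rho^0\ge c\}$ is connected, since it flows into $D_j$. Apply Lemma 3 to a small connected domain around it. ∎

### 4.2. Proof of Proposition 2 in case (M), for $c<1$

With unequal weights, the Hamiltonian we need is no longer slow. We construct $\xi$ near $D$ and transport it inwards.

**Step 1: Hamiltonians.** Put $\kappa=\max_i\kappa_i$. Make the following choices in order:

* $\eta<\min(1-c,\ \delta_0,\ 1/(48\kappa))$;
* numbers $1-\eta<c_1<c_2<c_3<1$;
* $\delta<\eta$ in §3.2, so small that $\rho>c_3$ on $D$;
* $\ell\in[3\kappa,4\kappa]$ that is not a period of the flow of $\rho$ on $X\setminus\mathbb L$.

Let $h$ be convex, zero on $[0,1-\eta]$, of slope $\kappa_j$ near $c_1$, and of slope $\ell$ on a neighbourhood of $[c_2,\infty)$. Let $h_0$ agree with $h$ on $[0,c_1]$ and have slope $\kappa_j$ afterwards. Put
$$H=h(\rho),\qquad H_0=h_0(p_j)\le H,\qquad a_1=h_0(1).$$
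Both Hamiltonians equal $a_1-r_j$ near $Z_j(c_1)$. Call $\{c_2\le\rho\le c_3\}$ the *neck*. It separates the *inside* $\{\rho<c_2\}$ from the *outside* $\{\rho>c_3\}$.

By (2) and (3), every outer-capped orbit of $H$ has action in $[0,12\kappa\eta]\subset[0,\frac14)$. The action is zero only for the constant orbits in $\{H=0\}$. The other inside orbits have mean index at least $2$. The outside orbits lie on $D$ and have mean index at least $2\ell\rho/\kappa>3$.

Let $\tilde H$ be a small nondegenerate perturbation of $H$ that equals $H$ near the neck and whose flow preserves each $D_i$ [BES, §2.5]. A generator of action $>-\frac12$ is $q^m$ times an outer-capped orbit, with $m\ge0$. The degree of an orbit is at least its mean index, and $\deg q=d>0$. Hence:

(∗) A generator of action $>-\frac12$ has degree at least $3$ if it lies outside. It has degree at least $2$ unless it comes from $\{H=0\}$.

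Let $z\in CF^2(\tilde H)$ be the PSS cocycle of $D_j$. It counts caps $u:\mathbb C\to M$ with $u(0)\in D_j$, whose Hamiltonian term is $\tilde H$ times a monotone cutoff function. For a cap ending inside, put $w(u)=\sum_i\kappa_i\,(u\cdot D_i)$.

**Step 2: positivity.** *We can choose regular data, cylindrical on the neck, so that every cap counted by $z$ ends inside and has $w(u)\ge\kappa_j$.*

As in [GP, BES], first take compatible almost complex structures that preserve each $D_i$, are cylindrical on the neck, and are otherwise generic. Caps and cylinders with output inside are then regular. Spheres of Chern number one that are not contained in $D$ are simple. They meet $D$, so they leave the neck and are regular. Thus $D$ and the spheres of Chern number one sweep out a set of codimension two. Generically, a cap with inside output of degree $0$ has $u(0)$ off this set.

Now take fully regular data converging to these, unchanged on the neck. There are finitely many generators of degree $2$. So if the claim fails all along the sequence, we obtain a Gromov limit violating it. The limit consists of a cap $u$, a chain of cylinders, and spheres of total Chern number $m\ge0$.

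Cap each orbit in the chain by the preceding non-spherical components. All these orbits have action $>-\frac12$, and the last one has degree $2-2m$. By (∗) it lies inside. So the last cylinder is regular, and its input has no larger degree. Continuing backwards, all the orbits lie inside, and the output of $u$ has degree between $0$ and $2-2m$.

Suppose $m>0$. Then $m=1$ and that degree is $0$. Moreover $u(0)$ lies on $D_j$ or on the bubble. We have excluded this.

So there are no bubbles, and $u(0)\in D_j$. No component lies in $D$, so positivity of intersections gives $w\ge\kappa_j$. This proves the claim.

**Step 3: the leading term.** *For small $\epsilon$, and a perturbation small compared with $\epsilon$, the cocycle $z$ has action $>a_1-\epsilon$. Its class in $\mathrm{gr}(H-a_1)$ is a unit along $Z_j(c_1)$.*

Let $F$ be $H$ or $H_0$. Consider a cap with $u(0)\in D_j$ and a monotone Hamiltonian term $F_s$ running from $0$ to $F$. Its output has action $E(u)+\iint\partial_sF_s(u)$, where $E$ is the geometric energy. If this tended to zero along a sequence, the caps would subconverge on compact sets to a point $y\in D_j$. The second term would then tend to $F(y)>0$, a contradiction.

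So these actions have a positive lower bound. It is uniform for compact families of data and small perturbations. By the usual cobordism argument, the caps of action at most $\frac12$ define a class
$$\Theta(F)\in HF^{(\epsilon,1/2]}(F).$$
This class is independent of the data, and continuation sends $\Theta(H_0)$ to $\Theta(H)$.

Lemma 3 applies to $H_0-a_1$ and gives
$$HF^{(\epsilon,1/2]}(H_0)=HF^{(a_1-\epsilon,1/2]}(H_0)\cong H^*(M,M\setminus D_j).$$
The class $\Theta(H_0)$ has degree $2$ and maps to $D_j\in H^2(M)$. All of this is defined over $\mathbb Z$, where $D_j$ has infinite order. So $\Theta(H_0)$ is the Thom class.

It follows that $\Theta(H)$ has a representative of action $>a_1-\epsilon$ whose leading term is the continuation image of the Thom class. By (∗), the complex $CF^{(\epsilon,1/2]}(\tilde H)$ vanishes in degree $1$. So $\Theta(H)$ has only one representative, namely the part of $z$ in this window. The claim now follows from Lemmas 3 and 1.

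**Step 4: transport.** We use the contact Fukaya trick of [TV]. Put $t=c/c_1\in(0,1)$. Let $\psi$ be a diffeomorphism of $M$ that is the Liouville flow for time $\log t$ on the inside and the identity on the outside, and that only reparametrizes $\rho$ on the neck.

Our almost complex structures are cylindrical on the neck, so their pushforwards are $\omega$-compatible. The Hamiltonian vector field of $H$ is carried to that of
$$H^t=t\,h(\rho/t).$$
The perturbations are carried to Hamiltonian perturbations, since $\psi$ is conformally symplectic off the neck. Thus $\psi$ identifies the Floer complexes, and $\psi_*z$ is a PSS cocycle of $D_j$ for $H^t$.

By Stokes' theorem, an inside generator has action $w$ plus its exact action. The exact action scales by $t$. So the new action is $(1-t)w+t\mathcal A$. By Steps 2 and 3, $\psi_*z$ has action $>a_t-\epsilon$, where
$$a_t=(1-t)\kappa_j+ta_1\le\kappa_j.$$

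Put $K=H^t-a_t$. Choosing $\epsilon$ below the gaps in its spectrum, we obtain $\xi=[\psi_*z]\in HF^{\ge0}(K)$. Property (b) holds by construction. The function $K$ is nondecreasing in $\rho$ and equals $\kappa_j(\rho-1)$ near $\rho=c$. Together with (1), this gives (a).

For (c), take a small domain $W$ around $Z_j(c_1)$, with cutoff $G$. Then $G^t=tG\circ\psi^{-1}$ is a cutoff for $\psi(W)\supset Z_j(c)$. The map $\psi$ identifies continuation from $H$ to $H+G$ with continuation from $H^t$ to $H^t+G^t$. In both pictures, the image of the leading term is represented by the part of the continued cocycle on the outer-capped orbits near the domain. This class has degree $2$, so it is a unit exactly when it is nonzero on each component of the domain. By Step 3 this holds in the first picture, and therefore also in the second. ∎

## 5. Proofs of Theorems A and E

**Lemma 4.** *In the situation of Proposition 2, let $Y\subset X_c$ be compact. For each $\lambda$ there is a $\Lambda_0$-linear operator $S$ on $A_\lambda(Y)$ with*
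$$T^{\kappa_j}S=T^{\kappa_j-a}D_j. \tag{4}$$
*If $Y=Z_j(c)$, then $S$ is invertible.*

*Proof.* By (a), $\xi$ defines compatible classes in $SH^{(a-\epsilon,\infty)}(Y)$ for all $\epsilon>0$. By definition, $SH^I(Y)=\varinjlim_{\epsilon\downarrow0}SH^{I+\epsilon}(Y)$. So multiplication by these classes defines maps $SH^I(Y)\to SH^{I+a}(Y)$. Let $S$ be their direct sum. Property (b) gives (4).

Now let $Y=Z_j(c)$, and take $W$ and $G$ as in (c). By Lemma 1, there is a class $\xi'\in\mathrm{gr}(-K+G)$ whose product with the image of $\xi$ in $\mathrm{gr}(K+G)$ is $1\in\mathrm{gr}(2G)$.

These Hamiltonians have finite spectrum. So for some $\hbar>0$, the same identity holds in the windows $(-\epsilon,\hbar]$ for all small $\epsilon$. On $Y$ we have $-K+G=a$ and $G=0$. Hence multiplication by $\xi'$ inverts $SH^I(Y)\to SH^{I+a}(Y)$ whenever $I$ has length less than $\hbar$. The five lemma extends this to every bounded window. ∎

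We say that $x\in H^*(M;\Lambda_{>0})$ *vanishes on* $Y$ if its image $x|_Y\in A_\lambda(Y)$ is zero for every $\lambda$. It then vanishes on all compact subsets of $Y$, and acts by zero on their groups $A_\lambda$.

**Lemma 5.** *Let $e$ be a primitive idempotent. There is an integer $b$, independent of $c$, such that:*

1. *$q^be$ vanishes on $X_c$ whenever $0<c<\sigma(e)$;*
2. *$q^be$ vanishes on $\{\rho^0\ge c\}$ whenever $\sigma(e)<c\le1$.*

*Proof.* For each $j$, put $a_0=\kappa_j(1-\sigma(e))$. Then $a_0\le v_e(D_j)$. So the operator $T^{-a_0}D_j\star$ on $eQH$ has integral characteristic polynomial, and its powers are bounded by Cayley–Hamilton. Choose $b$ so that
$$x_m:=T^{\,b-ma_0}\,D_j^{\star m}\star e\ \in\ T^{\kappa_j+1}H^*(M;\Lambda_0)$$
for all $m\ge0$ and all $j$. If $v_e(D_j)=a_0$, the inverse operator also has bounded powers, and we require the same for all $m\in\mathbb Z$. By (4), for $Y\subset X_c$,
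$$S(x_m|_Y)=(T^{a_0-a}x_{m+1})|_Y. \tag{5}$$

(1) Here $\sigma(e)>0$, so $v_e(D_j)=a_0$ for some $j$. For this $j$ we have $a>a_0$. On $Y=X_c$, equation (5) gives
$$x_0|_Y=T^{m(a-a_0)}S^m(x_{-m}|_Y).$$
This is zero in $A_\lambda(Y)$ for large $m$.

(2) Let $\sigma(e)<c\le1$, so that $a<a_0$ for every $j$. On $Y=Z_j(c)$, equation (5) gives
$$S^m(x_0|_Y)=T^{m(a_0-a)}x_m|_Y=0$$
for large $m$. Since $S$ is invertible, $x_0=q^be$ vanishes on $Z_j(c)$.

It remains to glue. Suppose an even class $x$ vanishes on basic sets $Y_1$ and $Y_2$. By (F4), $x|_{Y_1\cup Y_2}=\delta y$ for some $y$, and so $x^2|_{Y_1\cup Y_2}=\delta(xy)=0$. If the two sets are disjoint, then $x$ itself vanishes on their union. These statements hold for each $\lambda$ separately.

It follows that $x'=x_0^{2^N}$ vanishes on each level set $\{\rho^0=c'\}=\bigcup_jZ_j(c')$ with $c'>\sigma(e)$. Fix $\lambda$. Then $x'$ is zero in $A_\lambda$ of a neighbourhood of each such level set. Subdivide $[c,1]$ into closed intervals on whose preimages $x'$ is zero. The even-numbered intervals are pairwise disjoint, and so are the odd-numbered ones. Hence
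$$x'^2=q^{2^{N+1}b}e$$
is zero in $A_\lambda(\{\rho^0\ge c\})$. The exponent depends on neither $\lambda$ nor $c$. ∎

The uniformity of $b$ is what lets us pass to the skeleton itself. We also need the following consequence of (F4).

(†) Suppose that $M=Y_1\cup Y_2$ as in (F4), and that an even class $x$ vanishes on $Y_2$. Then $x^2$ kills the kernel and the cokernel of $A_\lambda(M)\to A_\lambda(Y_1)$.

Indeed, for $y\in A_\lambda(Y_1)$, the pair $(xy,0)$ comes from $A_\lambda(M)$. For $y$ in the kernel, $xy=\delta y'$ for some $y'$, and so $x^2y=\delta(xy')=0$.

**Proof of Theorem A(1).** Apply Lemma 5(2) and (†) to $M=X_c\cup\{\rho^0\ge c\}$, and take the direct limit as $c\downarrow\sigma$. Together with Lemma 5(1), this gives an integer $b$ such that for all $\lambda$:

* $q^be_\sigma$ kills the kernel and the cokernel of $A_\lambda(M)\to A_\lambda(X_\sigma)$;
* $q^b(1-e_\sigma)$ vanishes on $X_\sigma$.

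Let $P=e_\sigma QH\cap H^*(M;\Bbbk[[q]])$. This is a direct summand of $H^*(M;\Bbbk[[q]])=H(C(M))$ as a $\Bbbk[[q]]$-module. Choose cocycle representatives to obtain a chain map $P\to C(M)\to C(X_\sigma)$, and let $Q$ be its cone.

For an integer $\lambda$, the group $H(C(X_\sigma)/q^\lambda)$ is the summand $\alpha=-\frac12$ of $A_\lambda(X_\sigma)$. By the two statements above, the map $P/q^\lambda\to H(C(X_\sigma)/q^\lambda)$ has kernel killed by $q^b$ and cokernel killed by $q^{2b}$. So $q^{3b}$ kills $H(Q/q^\lambda)$.

Take $\lambda=3b+1$. Every cocycle $z_0\in Q$ then satisfies
$$q^{3b}z_0=dy_0+q^{3b+1}z_1$$
for some $y_0$ and $z_1$. The element $z_1$ is again a cocycle, because $Q$ is torsion-free. Iterating, and using completeness, we get $q^{3b}z_0=d\big(\sum_iq^iy_i\big)$. Hence
$$\text{the kernel and cokernel of }P\to H(C(X_\sigma))\text{ are killed by }q^{3b}. \tag{6}$$
Inverting $q$ gives $e_\sigma QH\cong SH_M(X_\sigma)$.

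By (6), no nonzero element of $H(C(X_\sigma))$ is divisible by all powers of $q$. The image of $q^b(1-e_\sigma)$ is so divisible, and is therefore zero. ∎

The same iteration applies over $\Lambda_0$, and in case (M) it applies degree by degree. So Theorem A(1) also holds over the universal Novikov field, and for the graded version of $SH_M$ used in [BSV].

We now turn to superheaviness, following the conventions of [MSV, §2]. The spectral invariant $c(x;H)$ is the largest action of a cocycle representing $\mathrm{PSS}(x)$. A compact set $Y$ is *$e$-superheavy* if
$$\mu(e;H):=\lim_{m\to\infty}\frac{c(e;mH)}m\ \ge\ \min_YH\quad\text{for all }H\in C^\infty(M).$$
The triangle inequality and Poincaré duality for spectral invariants give
$$c(y\star e;H)\ge c(y;H)+\mathrm{val}(e),\qquad c(e;-H)\ge-\sup\{c(y;H):\mathrm{val}(y\star e)\le0\}. \tag{7}$$

**Lemma 6.** *Let $M$ be any closed symplectic manifold, $e\ne0$ an idempotent, and $Y\subset M$ compact. Suppose that on each compact set disjoint from $Y$, some class $T^be$ vanishes. Then $Y$ is $e$-superheavy.*

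*Proof.* Write $Y=f^{-1}(0)$ with $f\ge0$ smooth. Put $Y_1=\{f\le\epsilon\}$ and $Y_2=\{f\ge\epsilon\}$. Statements (F4) and (†) do not need $\omega$ to be integral. So there is $b$ such that $T^{2b}e$ kills the kernel of $A_\lambda(M)\to A_\lambda(Y_1)$ for all $\lambda$.

Let $H\ge0$ vanish on $Y_1$. Let $x=e\star x$ be a nonzero class with $c(x;H)>\nu$. Then $\mathrm{PSS}(x)$ differs by a coboundary from a cocycle of action $>\nu$. After multiplying by $T^\beta$ with $\beta$ large, the primitive has positive action. So $T^\beta x$ restricts to zero in $A_{\beta+\nu}(Y_1)$.

Hence $T^{2b+\beta}x=0$ in $A_{\beta+\nu}(M)$, which gives $\mathrm{val}(x)+2b\ge\nu$. The number $\beta$, which depends on $H$, has cancelled. We conclude that
$$c(x;H)\le\mathrm{val}(x)+2b.$$
By (7), $c(e;-H)\ge\mathrm{val}(e)-2b$ for all such $H$. Therefore $\mu(e;-H)\ge0$.

Given a smooth function $F$ and $\eta>0$, we have $F\ge\min_YF-\eta-H$ for a suitable $\epsilon$ and such an $H$. So $\mu(e;F)\ge\min_YF$. ∎

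**Proof of Theorems A(2) and E.** Theorem A(2) follows from Lemmas 5 and 6.

If $Y$ is SH-full, then on any compact set disjoint from $Y$ the class $T\cdot1$ restricts to a torsion class over $\Lambda_0$. So some $T^b$ vanishes there, and Lemma 6 applies with $e=1$. The converse implication is proved in [MSV]. ∎

## 6. Proof of Theorem B

We must identify the reduction of $C(\mathbb L)$ modulo $q$. This is a locality statement of the kind developed in [He, Gr1], and it needs neither (R) nor (M).

Fix any $\rho$ from §3.2. Let $\widehat X$ be the completion of the Liouville domain $\{\rho\le\frac12\}$. Fix an almost complex structure on the collar $B=\{\frac14\le\rho\le\frac12\}$. Choose $\epsilon>0$ so that the Hamiltonian vector field $X_\rho$ has no closed orbit of period at most $2\epsilon$ in $B$. Let $\Sigma$ be a cylinder or a pair of pants, with a closed $1$-form $\beta$ equal to $dt$ or $2\,dt$ on each end.

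**Lemma 7.** *There is $\hbar\in(0,1)$ with the following property. Suppose that a smooth map $u$ from $\Sigma$ to $M$ or $\widehat X$ satisfies $(du-\epsilon X_\rho\otimes\beta)^{0,1}=0$ on $u^{-1}(B)$ and meets $\{\rho=\frac38\}$. Then its geometric energy $E$ on $u^{-1}(B)$ is at least $\hbar$.*

*Proof.* Locally on $\Sigma$, the flow of $X_\rho$ turns the equation into a Cauchy–Riemann equation with a domain-dependent almost complex structure. Fix $R$ so that balls of radius $2R$ centred in $\{|\rho-\frac38|\le\frac1{16}\}$ lie in $B$.

Suppose a disc of radius $\tau\ll R$ has its centre mapped into this set, and its image leaves the $R$-ball about that point. The monotonicity inequality, applied to about $R/\tau$ disjoint balls, shows that the graph over the doubled disc has area at least $\mathrm{const}\cdot R\tau$. This area is also at most $\mathrm{const}\cdot\tau^2+E$. For a fixed small $\tau$, this is impossible when $E$ is small.

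Now suppose $E(u_i)\to0$ and $\rho(u_i(z_i))=\frac38$. By the previous paragraph and elliptic estimates, $du_i-\epsilon X_\rho\otimes\beta\to0$ on the disc of radius $\tau/2$ about $z_i$. So $\rho\circ u_i\to\frac38$ there. By iteration, the same holds on balls of any fixed radius. A large enough ball contains a circle on which $\int\beta$ is $1$ or $2$. Its images subconverge to a closed orbit of period $\epsilon$ or $2\epsilon$, a contradiction. ∎

**Proposition 8.** *Let $I$ be a window of length at most $1$. Then $SH^I(\mathbb L)\cong SH^*(X;\Bbbk)$ if $I$ contains an integer, and $SH^I(\mathbb L)=0$ otherwise. For windows around $0$, the isomorphism respects products.*

*Proof.* By the long exact sequences, we may assume that $I$ has length less than $\hbar$.

On both $M$ and $\widehat X$, choose increasing cofinal sequences $H_i$ of Hamiltonians negative on $\mathbb L$, linear at infinity in the case of $\widehat X$. We can arrange that:

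* the two sets of Floer data agree on $\{\rho\le\frac12\}$;
* $H_i=\epsilon\rho+C_i$ on $B$, for constants $C_i$;
* $H_{i+1}-H_i\ge1$ on $\{\rho\ge\frac14\}$.

By Lemma 7, no solution counted in the window $I$ meets $\{\rho=\frac38\}$. So both direct systems split into an inner and an outer summand. An outer continuation solution would raise action by at least $1$, so the outer summands have zero direct limit.

The inner summands count the same solutions. Actions in $M$ and in $\widehat X$ agree modulo $\mathbb Z$. Therefore
$$SH^I(\mathbb L)\cong\bigoplus_{m\in\mathbb Z}\ \varinjlim_i HF^{I-m}_{\widehat X}(H_i),$$
where on the right we use only loops that are contractible in $M$. Applying Lemma 7 to the pair of pants shows that this identification respects products.

Now compute the right side with a different cofinal sequence. Take convex smoothings of $\max(-\epsilon_i,\ \ell_i\rho-2\epsilon_i)$, with $\epsilon_i\to0$ and $\ell_i\to\infty$. All their orbits have outer caps, so they are contractible in $M$. All their exact actions lie in $[-2\epsilon_i,0)$. So the direct limit in a window $(\alpha,\beta]$ is $SH^*(X)$ if $\alpha<0\le\beta$, and is zero otherwise. ∎

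**Proof of Theorem B.** The complex $C=C(\mathbb L)$ is complete and torsion-free. Hence $C=(C/q)[[q]]$, with differential $d_0+qd_1+\cdots$. By Proposition 8,
$$H(C/q,d_0)=SH^{(-1/2,1/2]}(\mathbb L)\cong SH^*(X;\Bbbk).$$
Choose a deformation retraction of $(C/q,d_0)$ onto its cohomology. The series in the homological perturbation lemma converge $q$-adically. They give a differential $\partial\equiv0\bmod q$ on $SH^*(X)[[q]]$, together with a homotopy equivalence to $C$.

Thus $\mathcal H=H(C(\mathbb L))$. Statement (6) with $\sigma=0$ bounds its torsion and gives $\mathcal H[q^{-1}]\cong e_0QH$. ∎
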